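\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\operatorname{\mathbb E}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fp}{\mathfrak p}

\title{Arithmetic functions along systems of quadratic forms and applications to equidistribution and ergodic theory}
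\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $Q_1,\dots,Q_r$ be pairwise non-proportional, nondegenerate integral quadratic forms in $n\ge7$ variables, where $r$ is arbitrary. We show that the average
\[
\frac1{N^n}\sum_{v\in\{1,\dots,N\}^n}f_1(Q_1(v))\cdots f_r(Q_r(v))
\]
of bounded functions is small as soon as one $f_i$ is Gowers uniform of sufficiently high order. This proves Chowla's conjecture for the polynomial $Q_1\cdots Q_r$. It also shows that the numbers of prime factors $\Omega(Q_1(v)),\dots,\Omega(Q_r(v))$ are asymptotically independent, and that the largest prime factors obey a joint Dickman law. For example, the points $(\Omega(Q_1(v))^{c_1},\dots,\Omega(Q_r(v))^{c_r})$, with $c_i>0$, are uniformly distributed mod~$1$ exactly when every $c_i$ is a non-integer larger than $\frac12$.
\end{abstract}

\section{Introduction}

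Write $[N]=\{1,\dots,N\}$, and let $\E$ denote the average over a finite set. For a nonzero integer $m$, let $\Omega(m)$ be the number of prime factors of $|m|$ counted with multiplicity. Put $\Omega(0)=0$ and $\lambda(m)=(-1)^{\Omega(m)}$. Bergelson, Reilly and Richter \cite[Theorem 1.2]{BRR} proved that, uniformly over all sequences $a$ with $\|a\|_\infty\le1$,
\begin{equation}\label{brr}
\E_{m\le N}a(\Omega(m))=\E^{2\mathrm{bin}}_{k\le\lfloor\log\log N\rfloor}a(k)+o_{N\to\infty}(1),
\end{equation}
where
\[
\E^{2\mathrm{bin}}_{k\le L}a(k)=\frac1{2^{L+1}}\sum_{k=1}^{2L}\binom L{\lfloor k/2\rfloor}a(k).
\]
This formula contains the prime number theorem and the ergodic theorem of Bergelson and Richter \cite{BR}. When $m$ is replaced by the values of a polynomial $F\in\Z[x_1,\dots,x_n]$, already the case $a(k)=(-1)^k$ is a well-known problem. Chowla's conjecture predicts that
\begin{equation}\label{chowla}
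\lim_{N\to\infty}\E_{v\in[N]^n}\lambda(F(v))=0
\end{equation}
unless $F$ is a constant times a square.

Two general methods are available for polynomials with many factors. Higher order Fourier analysis treats any number of \emph{linear} factors in a fixed number of variables \cite{GT10,GT12,GTZ}. It also allows one additional binary quadratic factor \cite[Theorem 2.6]{FH}; see \cite{AW} for recent work on primes in that setting. The circle method treats nonlinear factors \cite{Birch,DS,DLS}, but the number of variables has to grow with the number of factors. For $r$ quadratic forms, Rydin Myerson \cite{RM} needs $n\ge9r$; see also \cite{KY}. Some growth is inherent in that approach, because for $r>n$ the vectors of values lie on a proper subvariety of $\Z^r$.

In this paper we treat any number of quadratic forms in seven or more variables.

\begin{definition}
For $f\colon\Z\to\C$ let $\partial_hf(m)=f(m+h)\overline{f(m)}$. For $s\in\N$ and $X\ge1$, the \emph{Gowers norm} of $f$ is
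\[
\|f\|_{U^s(X)}=\Big(X^{-s-1}\sum_{m,h_1,\dots,h_s\in\Z}\partial_{h_1}\cdots\partial_{h_s}\big(f1_{[-X,X]}\big)(m)\Big)^{1/2^s}.
\]
\end{definition}

These are seminorms, and $\|f\|_{U^s(X)}\ll_s\|f\|_{U^{s+1}(X)}$. Our main result is a generalized von Neumann theorem for quadratic forms.

\begin{theorem}\label{main}
Let $n\ge7$ and let $Q_0,Q_1,\dots,Q_r$ be integral quadratic forms in $n$ variables. Assume that $Q_0$ is nondegenerate and that none of $Q_1,\dots,Q_r$ is a scalar multiple of $Q_0$. Fix $C\ge1$ with $|Q_0|\le C$ on $[0,1]^n$. For every $\varepsilon>0$ there are $s\in\N$ and $\eta>0$ with the following property. If $N\ge1/\eta$, if $f_0,\dots,f_r\colon\Z\to\C$ are bounded by $1$, and if $\|f_0\|_{U^s(CN^2)}\le\eta$, then
\[
\Big|\E_{v\in[N]^n}f_0(Q_0(v))f_1(Q_1(v))\cdots f_r(Q_r(v))\Big|\le\varepsilon .
\]
\end{theorem}

The functions $f_1,\dots,f_r$ are arbitrary, and the forms may be definite, indefinite or linearly dependent. Non-proportionality is necessary, as $Q_1=Q_0$ and $f_1=\overline{f_0}$ shows. Unlike in the linear case, the order $s$ produced by the proof depends on $\varepsilon$. We do not expect the bound $n\ge7$ to be optimal.

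A multiplicative function $f\colon\N\to\C$ with $|f|\le1$ is \emph{aperiodic} if it has mean zero on every infinite arithmetic progression. Frantzikinakis and Host \cite[Theorem 2.5]{FH} showed that all Gowers norms of such a function tend to zero. For $\lambda$ this is due to Green, Tao and Ziegler \cite{GT12,GTZ}. Extend $f$ to an even function on $\Z$. Theorem~\ref{main} then gives the following.

\begin{theorem}\label{thm-chowla}
Let $Q_0,\dots,Q_r$ be as in Theorem~\ref{main}. If $f_0$ is an aperiodic multiplicative function and $f_1,\dots,f_r$ are bounded, then
\[
\lim_{N\to\infty}\E_{v\in[N]^n}f_0(Q_0(v))\cdots f_r(Q_r(v))=0.
\]
In particular, Chowla's conjecture \eqref{chowla} holds for every product $F$ of linear and quadratic forms in $n\ge7$ variables in which some nondegenerate quadratic factor has odd multiplicity.
\end{theorem}

Linear factors $\ell$ are covered because $\lambda(\ell(v))$ is a function of $\ell(v)^2$. We also obtain the analogue of \eqref{brr}.

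\begin{theorem}\label{thm-indep}
Let $Q_1,\dots,Q_r$ be pairwise non-proportional, nondegenerate integral quadratic forms in $n\ge7$ variables. Uniformly over all sequences $a_1,\dots,a_r$ bounded by $1$,
\begin{align*}
\E_{v\in[N]^n}\prod_{i=1}^ra_i(\Omega(Q_i(v)))
&=\prod_{i=1}^r\E_{m\le N}a_i(\Omega(m))+o_{N\to\infty}(1)\\
&=\prod_{i=1}^r\E^{2\mathrm{bin}}_{k\le\lfloor\log\log N\rfloor}a_i(k)+o_{N\to\infty}(1).
\end{align*}
\end{theorem}

Independence of this kind was proved for the pair $\Omega(m),\Omega(m+1)$ with logarithmic averages by Charamaras and Richter \cite{CR}. For ordinary averages see \cite{WYi}, which builds on the two-point Chowla theorem \cite{OAI}.

In the rest of the introduction, $Q_1,\dots,Q_r$ are as in Theorem~\ref{thm-indep}.

\subsection*{Applications to equidistribution}

Weyl's criterion turns Theorem~\ref{thm-indep} into the next statement.

\begin{corollary}
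Let $h_1,\dots,h_r$ be real sequences. The points
\[
\big(h_1(\Omega(Q_1(v))),\dots,h_r(\Omega(Q_r(v)))\big),\qquad v\in[N]^n,
\]
become uniformly distributed in $\R^r/\Z^r$ as $N\to\infty$ if and only if each sequence $(h_i(\Omega(m)))_{m\in\N}$ is uniformly distributed mod~$1$.
\end{corollary}

For Hardy field functions of polynomial growth, the latter condition is characterized in \cite[Theorem 1.3]{BRR}. For $h_i(x)=x^{c_i}$ with $c_i>0$, it says that $c_i\in(\frac12,\infty)\setminus\N$. Similarly, the vector $(\Omega(Q_i(v)))_{i\le r}$ is equidistributed modulo every integer.

Theorem~\ref{main} also applies to the sizes of the prime factors. Let $P^+(m)$ be the largest prime factor of $m$, and let $\rho$ be the Dickman function.

\begin{corollary}\label{cor-dickman}
For any $u_1,\dots,u_r\ge1$, the proportion of $v\in[N]^n$ such that $P^+(Q_i(v))\le N^{2/u_i}$ for all $i$ tends to $\rho(u_1)\cdots\rho(u_r)$.
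\end{corollary}

This asymptotic formula is conjectured for general polynomials in \cite[\S1]{Lachand}, where it is proved for products of linear forms.

\subsection*{Applications to ergodic theory}

By \cite[Theorem A]{BR}, the sequence $(T^{\Omega(m)}x)_{m\in\N}$ is equidistributed for every point $x$ of a uniquely ergodic system. Theorem~\ref{thm-indep} and the Stone--Weierstrass theorem give a joint version, with no disjointness assumption on the systems.

\begin{corollary}
Let $(X_i,\mu_i,T_i)$, $1\le i\le r$, be uniquely ergodic systems and let $x_i\in X_i$. For every $g\in C(X_1\times\dots\times X_r)$,
\[
\lim_{N\to\infty}\E_{v\in[N]^n}g\big(T_1^{\Omega(Q_1(v))}x_1,\dots,T_r^{\Omega(Q_r(v))}x_r\big)=\int g\,d(\mu_1\otimes\dots\otimes\mu_r).
\]
\end{corollary}

Wang and Yi have conjectured that $T^{\Omega(F(v))}x$ is equidistributed for every uniquely ergodic system, apart from obvious exceptional polynomials $F$. Wang and Yang \cite{WYa} prove this when $F$ has degree $d$ and Birch rank greater than $(d-1)2^{d-1}$. A reducible form has Birch rank at most $2$, so their theorem does not reach $F=Q_1\cdots Q_r$ with $r\ge2$. For this $F$, Theorem~\ref{thm-indep} proves the conjecture for ergodic rotations of compact groups, since characters factor. We do not prove it for all systems. That would require functions of $\sum_i\Omega(Q_i(v))$ which are not products.

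\subsection*{Structure of the paper}

A quadratic form has many rational isometries. We use them to arrange the lattice points in clusters of bounded size, on which $Q_1,\dots,Q_r$ take far fewer distinct values than $Q_0$. If the values of $f_0\circ Q_0$ on a cluster behave like independent signs, then a union bound shows that no choice of $f_1,\dots,f_r$ correlates with them. This is a finitary counterpart of Furstenberg's disjointness of Bernoulli and zero entropy systems \cite{Fur}. Combining concentration with a count of patterns is also the mechanism behind Tao's entropy decrement argument \cite{Tao}.

The independence we need is again a statement about a system of quadratic forms. The new system is much larger, but it has a special shape. After two such reductions we reach a system to which Bergelson's PET induction \cite{Ber} applies.

In Section~\ref{s2} we prove the union bound and state the two special cases. They are proved in Sections~\ref{s3} and~\ref{s4}. In Section~\ref{s5} we deduce Theorem~\ref{main}. Section~\ref{s6} contains the proofs of Theorem~\ref{thm-indep} and Corollary~\ref{cor-dickman}.

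\section{Two special cases and a removal lemma}\label{s2}

In Sections~\ref{s2}--\ref{s5} the parameter $N$ tends to infinity along some sequence. Functions may depend on $N$, whereas forms, lattices and sets of primes do not. We call $f\colon\Z\to[-1,1]$ \emph{uniform} if, for some fixed $C$, it is supported in $[-CN^2,CN^2]$ and $\|f\|_{U^s(CN^2)}\to0$ for every $s$. We extend $f$ by zero to $\Q$. If $f$ is uniform and $q\in\N$ is fixed, then $m\mapsto f(m/q)$ is uniform.

Let $V=\Q^n$. A \emph{region} is a finite union of sets of the form $N\mathcal J\cap\Gamma$. Here $\mathcal J\subset\R^n$ is a fixed bounded Jordan measurable set, and $\Gamma\subset V$ is a fixed coset of a lattice of rank $n$. The class of regions is closed under unions, intersections, differences and the action of $GL_n(\Q)$. For every region $\cR$, the ratio $|\cR|/N^n$ converges.

\begin{definition}
Finitely many functions $G_t\colon V\to[-1,1]$, $t\in T$, are \emph{uncorrelated} if
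\[
\sum_{\xi\in\cR}\prod_{t\in T'}G_t(\xi)=o(N^n)
\]
for every region $\cR$ and every nonempty $T'\subset T$.
\end{definition}

Here are the two special cases. In both, $f$ is uniform and all forms and maps are rational.

\begin{proposition}\label{p1}
Let $V=V_1\oplus V_2$ with $\dim V_1\ge3$, and let $S$ be a nondegenerate quadratic form on $V_1$. Let $q_1,\dots,q_l$ be quadratic forms on $V_2$ such that every $q_j$, and every $q_i-q_j$ with $i\ne j$, has rank at least $2$. Then the functions $f(S(u)+q_j(y))$, $1\le j\le l$, are uncorrelated.
\end{proposition}

\begin{proposition}\label{p2}
Let $V=U\oplus\Q^2$ with $\dim U\ge5$, and let $S$ be a nondegenerate quadratic form on $U$. Let $A_1,\dots,A_l\colon\Q^2\to U$ be linear maps and let $R_1,\dots,R_l$ be binary quadratic forms. Assume that $R_i-R_j$ has rank $2$ whenever $i\ne j$ and $A_i=A_j$. Then the functions $f(S(u+A_jx)+R_j(x))$, $1\le j\le l$, are uncorrelated.
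\end{proposition}

We pass from Proposition~\ref{p1} to Proposition~\ref{p2}, and from there to Theorem~\ref{main}, by means of the next lemma. In it, the pairs $(A,\xi)$ with a given \emph{base point} $\xi$ form a cluster, and $\kappa_i(A)$ determines the argument of the $i$-th function.

\begin{lemma}\label{removal}
Let $\cA$ be a fixed finite set of labels, and let $\kappa_0,\dots,\kappa_r$ be fixed maps defined on $\cA$, where $r\ge1$. For each $A\in\cA$ let $\cR_A$ be a region, and put $\cE=\{(A,\xi):\xi\in\cR_A\}$. Assume the following.
\begin{enumerate}[label=(\roman*)]
\item For all $\xi$ and $t$, at most $L$ labels $A$ satisfy $(A,\xi)\in\cE$ and $\kappa_0(A)=t$.
\item There are at most $\cK$ distinct triples $(i,\kappa_i(A),\xi)$ with $1\le i\le r$ and $(A,\xi)\in\cE$.
\item The functions $G_t$, $t\in\kappa_0(\cA)$, are uncorrelated.
\end{enumerate}
Then, for arbitrary functions $g_1,\dots,g_r$ with values in $[-1,1]$,
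\[
\Big|\sum_{(A,\xi)\in\cE}G_{\kappa_0(A)}(\xi)\prod_{i=1}^rg_i(\kappa_i(A),\xi)\Big|\le3\sqrt{L\cK|\cE|}+o(N^n).
\]
\end{lemma}

\begin{proof}
Partition $\bigcup_A\cR_A$ into finitely many regions $\cR$, on each of which the set $E=\{A:\xi\in\cR_A\}$ is constant. Those with $|\cR|=o(N^n)$ can be ignored. Fix one of the others, and let $k\ge1$ be the number of distinct pairs $(i,\kappa_i(A))$ with $i\ge1$ and $A\in E$.

For given $\xi\in\cR$, the sum over $A\in E$ is an affine function of each of the $k$ numbers $g_i(t,\xi)$. Its absolute value is therefore at most the maximum $M(\xi)$ obtained when these numbers range over $\pm1$. Each of the $2^k$ choices of signs gives a sum $\sum_tc_tG_t(\xi)$ with coefficients independent of $\xi$. By (i), $\sum_tc_t^2\le L|E|$.

For $|x|\le1$ we have $e^{cx}\le\cosh c+x\sinh c$. Expanding the product and using (iii), we obtain for fixed $\theta>0$ and large $N$
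\[
\E_{\xi\in\cR}\,e^{\pm\theta\sum_tc_tG_t(\xi)}\le(1+o(1))\prod_t\cosh(\theta c_t)\le2e^{\theta^2L|E|/2}.
\]
Sum over all choices of signs and apply Jensen's inequality. This gives
\[
\theta\,\E_{\xi\in\cR}M(\xi)\le(k+2)\log2+\tfrac12\theta^2L|E|.
\]
With $\theta=\sqrt{k/(L|E|)}$ we get $\sum_{\xi\in\cR}M(\xi)\le3\sqrt{L\cdot k|\cR|\cdot|E||\cR|}$. The sum of $k|\cR|$ over all parts is at most $\cK$, and the sum of $|E||\cR|$ is at most $|\cE|$. The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\section{Proof of Proposition~\ref{p1}}\label{s3}

The form $S$ supplies a free variable, which reduces Proposition~\ref{p1} to a statement about polynomial progressions. Such statements are known in great generality through the concatenation method of Tao and Ziegler \cite{TZ}. Our rank assumption allows a short direct proof.

\begin{lemma}\label{pet}
Let $q_1,\dots,q_l$, $l\ge1$, be integral quadratic forms on $\Z^k$ of rank at least $2$. Let $Y=\Z^k\cap[-C'N,C'N]^k$ with $C'>0$ fixed. If $f$ is uniform and $g_1,\dots,g_l\colon\Z\to[-1,1]$ are arbitrary, then
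\[
\sum_{y\in Y}\Big|\sum_{m\in\Z}f(m)\prod_{j=1}^lg_j(m+q_j(y))\Big|=o(N^{k+2}).
\]
\end{lemma}

\begin{proof}
For $F\colon\Z\times\Z^k\to[-1,1]$ put $\Lambda(F)=N^{-k-2}\sum_{y\in Y}|\sum_mF(m,y)|$. Suppose that
\[
F(m,y)=g(m+P(y))F'(m,y),
\]
where $|g|,|F'|\le1$, where $P=O(N^2)$ on $Y$, and where $F'$ vanishes unless $m=O(N^2)$. Replace the absolute values by signs, substitute $m\mapsto m-P(y)$, and apply Cauchy--Schwarz in $m$. We obtain
\begin{equation}\label{step}
\Lambda(F)^2\ll\E_{h\in Y-Y}\Lambda(F'_h),\qquad F'_h(m,y)=F'(m,y)\,F'\big(m+P(y)-P(y+h),\,y+h\big).
\end{equation}
We call this \emph{removing} the factor $g(m+P(y))$. Every other factor $g'(m+P'(y))$ is kept, and is joined by the new factor
\[
g'\big(m+P'(y)+(P'-P)(y+h)-(P'-P)(y)\big).
\]
All our polynomials have degree at most $2$ in $y$, so the new factor has the same quadratic part as $P'$. If $P$ and $P'$ have the same quadratic part, then the old and the new factor merge into a single function of $m+P'(y)$.

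We start with the product in the lemma and sort its factors into classes by their quadratic part. Removing a factor lowers the size of its own class by one and doubles the other classes. So we can empty the nonzero classes one after another, in a number $t\ge1$ of steps depending only on $q_1,\dots,q_l$. With $h_1,\dots,h_t$ the shifts used, what remains is
\[
f(m)\prod_{\omega\in\{0,1\}^t\setminus\{0\}}f(m+\ell_\omega\cdot y+c_\omega),\qquad \ell_\omega=\sum_{a=1}^t\omega_aM_ah_a .
\]
Here $c_\omega$ depends only on the shifts, and each $-M_a$ is the Hessian matrix of some $q_j$.

Next we remove the $s=2^t-1$ factors with $\omega\ne0$, using shifts $h'_\omega$. All factors now have quadratic part zero, so each step replaces the first factor by a multiplicative derivative. Hence the original quantity satisfies
\begin{equation}\label{afterpet}
\Lambda^{2^{t+s}}\ll\E_h\E_{h'}\,N^{-2}\Big|\sum_m\partial_{d_1}\cdots\partial_{d_s}f(m)\Big|,
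\end{equation}
where $d_1,\dots,d_s$ are the numbers $-\ell_\omega\cdot h'_\omega$.

Each $M_a$ has rank at least $2$. So for each $\omega\ne0$ there are two coordinates $(b_1,b_2)$ of $\ell_\omega$ that are $O(N)$ and take any given pair of values with probability $O(N^{-2})$ as $h$ varies. Let $0<\eta<1$. The number of nonzero pairs of size $O(N)$ with $\max(|b_1|,|b_2|)<\eta N\gcd(b_1,b_2)$ is
\[
\ll\sum_{g\le1/\eta}\eta^2N^2+\sum_{g>1/\eta}N^2/g^2\ll\eta N^2 .
\]
Thus, outside a proportion $O(\eta)+o(1)$ of the $h$, we have $\max(|b_1|,|b_2|)\ge\eta N\gcd(b_1,b_2)>0$ for every $\omega$.

For such $h$, an equation $b_1x_1+b_2x_2=d$ has $O(1/\eta)$ solutions of size $O(N)$. So $d_1,\dots,d_s$ are independent, and each takes any value with probability $O(\eta^{-1}N^{-2})$. By Cauchy--Schwarz, the right side of \eqref{afterpet} is
\[
\ll\eta+o(1)+\eta^{-s}N^{-2s-2}\sum_{d_1,\dots,d_s}\Big|\sum_m\partial_{d_1}\cdots\partial_{d_s}f(m)\Big|\ll\eta+o(1)+\eta^{-s}\|f\|_{U^{s+1}(CN^2)}^{2^s}.
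\]
Let $N\to\infty$ and then $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p1}]
The hypotheses pass to subfamilies, so it suffices to treat the product of all $l$ functions over a region $\cR$. Diagonalize $S$ and move all but three of its variables into $V_2$; this preserves the hypotheses. Rescale the coordinates so that $\cR\subset\Z^3\times\Z^k$, where $k=n-3$. After replacing $f$ by $f(\cdot/q)$ for a suitable $q$, all forms are integral. Approximating by boxes and splitting into residue classes, we may assume that $\cR=I\times J$ with $I\subset\Z^3$ and $J\subset\Z^k$.

Let $r(m)=\#\{u\in I:S(u)=m\}$. We have $\sum_mr(m)^2\ll N^4$. Indeed, $S(u)=S(u')$ reads $\sum_{i=1}^3c_ix_iz_i=0$ with $x=u-u'$ and $z=u+u'$. For $x\ne0$, the vector $z$ lies in a plane lattice of covolume $\asymp|x|/\gcd(x)$ that is spanned by vectors of length $O(N)$. This gives $O(N^2\gcd(x)/|x|)$ solutions, and the sum over $x$ is $O(N^4)$. The case $x=0$ contributes $O(N^3)$.

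By Cauchy--Schwarz,
\[
\Big|\sum_mr(m)\sum_{y\in J}\prod_jf(m+q_j(y))\Big|^2\ll N^4\sum_{y,y'\in J}\sum_m\prod_jf(m+q_j(y))f(m+q_j(y')).
\]
Substitute $m\mapsto m-q_1(y)$. The forms $q_j(y)-q_1(y)$ for $j\ge2$, and $q_j(y')-q_1(y)$ for $j\ge1$, have rank at least $2$ on $\Z^{2k}$. Lemma~\ref{pet} bounds the right side by $o(N^{2k+6})=o(N^{2n})$.
\end{proof}

\section{Proof of Proposition~\ref{p2}}\label{s4}

Each form in Proposition~\ref{p2} is invariant under rotations of a plane in $U$ about its own centre. We use these rotations to remove all the centres but one. The centre that is kept will depend on the point.

\begin{proof}[Proof of Proposition~\ref{p2}]
Again it suffices to treat the product of all $l$ functions over a region $\cR$. Group the indices $j$ into sets $J_1,\dots,J_k$ according to the value of $A_j$, and write $A^{(a)}$ for the value on $J_a$.

\emph{Step 1: coordinates.} The real planes on which $S$ is definite form a nonempty open set. So we can choose a rational plane $\Pi\subset U$ on which $S$ is definite, and such that the orthogonal projections $\alpha_a$ of the maps $A^{(a)}$ to $\Pi$ are distinct. Identify $\Pi$ with $K=\Q(\sqrt{-d})$, $d\in\N$, so that $S|_\Pi=c\Nm$. Write $u=(w,u')\in\Pi\oplus\Pi^\perp$ and $A^{(a)}=(\alpha_a,A'_a)$. Put $\cO=\Z[\sqrt{-d}]$. After rescaling the coordinates we may assume that
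\[
\cR\subset\cO\times\Z^{n-4}\times\Z^2,\qquad \alpha_a(\Z^2)\subset\cO .
\]
The product to be estimated is $\prod_{a=1}^k\Phi_a(\Nm(w+\alpha_ax),u',x)$, where
\[
\Phi_a(\nu,u',x)=\prod_{j\in J_a}f\big(c\nu+S(u'+A'_ax)+R_j(x)\big).
\]

Fix $a$ and $D\in\N$. We claim that, as $\beta$ runs over any finite set of linear maps $\Q^2\to K$, the functions
\begin{equation}\label{Gbeta}
G_\beta(z,u',x)=\Phi_a\big(\Nm(z+\beta x)/D,\,u',x\big)
\end{equation}
are uncorrelated. Take $u'+A'_ax$ as a new variable in $\Pi^\perp$, a space of dimension at least $3$. We apply Proposition~\ref{p1} to the forms
\[
q_{\beta,j}(z,x)=(c/D)\Nm(z+\beta x)+R_j(x),\qquad j\in J_a .
\]
Each has rank at least $2$. For $i\ne j$, the difference $q_{\beta,i}-q_{\beta,j}=R_i-R_j$ has rank $2$. For $\beta\ne\beta'$, the difference $q_{\beta,i}-q_{\beta',j}$ vanishes on the $z$-plane and has a nonzero term bilinear in $z$ and $x$, so its rank is at least $2$. This proves the claim. It also settles the case $k=1$, so assume that $k\ge2$.

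\emph{Step 2: clusters.} The primes $p=\pi\bar\pi$ with $\pi\in\cO$ have positive density, by Chebotarev's theorem. Let $\cP$ be a finite set of such primes with $\mu=\sum_{p\in\cP}1/p$ large. We omit the divisors of $2d$, and the finitely many $p$ for which some $\alpha_a-\alpha_b$, $a\ne b$, vanishes modulo $\pi$ or $\bar\pi$. Implied constants below are independent of $\cP$.

Put $D=\prod_{p\in\cP}p$. Let $\cD$ consist of the $2^{|\cP|}$ products $\delta$ formed by choosing one of $\pi,\bar\pi$ for each $p\in\cP$. Thus $|\delta|=\sqrt D$. Let $\cB$ be the set of linear maps $B\colon\Z^2\to\cO$ that send both standard basis vectors to numbers of modulus at most $\sqrt D$. Put $Z=|\cD||\cB|N^n$.

Consider all triples consisting of a point $(w,u',x)\in\cR$, an element $\delta\in\cD$ and a map $B\in\cB$. Each point occurs exactly $|\cD||\cB|$ times. To a triple we attach the label $(\delta,B)$, the base point
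\[
\xi=(z,u',x),\qquad z=\delta w-Bx,
\]
and the maps $\beta_a=B+\delta\alpha_a$. The label and the base point determine the triple. We have
\[
z+\beta_ax=\delta(w+\alpha_ax),\qquad \Nm(w+\alpha_ax)=\Nm(z+\beta_ax)/D .
\]
So the $a$-th factor of our product depends only on $\beta_a$ and $\xi$. All the $\beta_a$ lie in a set of $O(|\cB|)$ maps.

Let $e_a$ be the number of $p\in\cP$ that divide $z+\beta_ax$ in $\cO$. Then $z+\beta_ax$ is divisible by exactly $2^{e_a}$ elements of $\cD$.

Fix $\delta$. If $\pi$ is the factor of $p$ occurring in $\delta$, then $p$ contributes to $e_a$ exactly when $\bar\pi\mid w+\alpha_ax$. For $(w,x)$ uniformly distributed modulo $D$, this event has probability $1/p$. The events for different $p$ are independent, and so are the two events for the same $p$ and $a\ne b$. Thus $e_a-e_b$ is a sum of independent bounded variables with mean zero and total variance $\asymp\mu$. By the inequalities of Berry--Esseen and Chebyshev, for large $N$ all but $O(\mu^{-1/6}Z)$ triples satisfy
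\[
e_a\le2\mu\quad\text{and}\quad|e_a-e_b|>\mu^{1/3}\qquad\text{for all }a\ne b .
\]
We sort these triples into $O(\mu)$ classes, according to the index $a$ for which $e_a$ is least and the value $e=e_a$.

\emph{Step 3: removal.} Apply Lemma~\ref{removal} to one class. We take $\kappa_0=\beta_a$, and the $\beta_b$ with $b\ne a$ as the remaining maps. The base points with a given label form a region, because the class is defined by congruences. Hypothesis (iii) is the claim about \eqref{Gbeta}.

Given $\xi$ and $\beta_a$, the element $\delta$ must divide $z+\beta_ax$, and it determines $B$. So (i) holds with $L=2^e$.

For (ii), let $b\ne a$. The pair $(\beta_b,\xi)$ is determined by $\beta_b$, $u'$, $x$ and the number $z+\beta_bx$. This number has modulus $O(\sqrt DN)$ and is divisible by more than $2^{e+\mu^{1/3}}$ elements of $\cD$. Each $\delta\in\cD$ has $O(N^2)$ multiples of this size. Hence there are $O(2^{-e-\mu^{1/3}}|\cD|N^2)$ possibilities for the number, and
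\[
\cK\ll2^{-e-\mu^{1/3}}Z .
\]

Since $|\cE|\ll Z$, the class contributes $O(2^{-\mu^{1/3}/2}Z)+o(N^n)$. Summing over the classes and dividing by $Z$, we find that
\[
\limsup_{N\to\infty}N^{-n}\Big|\sum_{(u,x)\in\cR}\prod_{j=1}^lf\big(S(u+A_jx)+R_j(x)\big)\Big|\ll\mu^{-1/6}+\mu\,2^{-\mu^{1/3}/2}.
\]
Letting $\mu\to\infty$ completes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{s5}

Suppose that Theorem~\ref{main} fails for some $\varepsilon$. Then along a sequence $N\to\infty$ there are counterexamples for which all Gowers norms of $f_0$ tend to zero. We may truncate $f_0$ and pass to real and imaginary parts. We may also assume that $r\ge1$. It therefore suffices to prove the following.

\begin{theorem}\label{seq}
Let $Q_0,\dots,Q_r$ be as in Theorem~\ref{main}, with $r\ge1$. Let $f$ be uniform, and let $f_1,\dots,f_r\colon\Q\to[-1,1]$ be arbitrary. For every region $\cR$,
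\[
\sum_{v\in\cR}f(Q_0(v))\prod_{i=1}^rf_i(Q_i(v))=o(N^n).
\]
\end{theorem}

We split a binary form off each $Q_i$, and then use sublattices of $\Z^2$ to form clusters. The first lemma gives the splitting.

\begin{lemma}\label{coords}
There is a decomposition $V=U\oplus\Q^2$ in which
\[
Q_i(u,x)=S_i(u+C_ix)+R_i(x)\qquad(0\le i\le r),
\]
with rational quadratic forms $S_i,R_i$ and rational linear maps $C_i$, such that the following hold. The form $S_0$ is nondegenerate, and $R_0$ is irreducible over $\Q$, with splitting field $K_0$. For each $i\ge1$, either $R_i$ has rank at most $1$, or $R_i$ is irreducible with splitting field $K_i\ne K_0$.
\end{lemma}

\begin{proof}
We take $U=\ker a\cap\ker b$ for suitable $a,b\in V^*$.

Suppose first that $Q_i$ is degenerate. If its radical has dimension at least $2$, then for generic $(a,b)$ the radical and $U$ span $V$, and we can take $R_i=0$. If the radical has dimension $1$, then $Q_i|_U$ is nondegenerate for generic $(a,b)$, and completing the square gives an $R_i$ of rank $1$.

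If $Q_i$ is nondegenerate, let $Q_i^*$ be the dual form on $V^*$, with bilinear form $\langle\cdot,\cdot\rangle_i$. Put
\[
\Delta_i(a,b)=\langle a,b\rangle_i^2-Q_i^*(a)Q_i^*(b).
\]
When $\Delta_i(a,b)\ne0$, the form $Q_i|_U$ is nondegenerate. Completing the square then gives a form $R_i$ dual to the restriction of $Q_i^*$ to the span of $a$ and $b$. Its splitting field is $\Q(\sqrt{\Delta_i(a,b)})$.

For $a\ne0$, the quadratic form $\Delta_i(a,\cdot)$ has rank $n-1$ if $Q_i^*(a)\ne0$, and rank $1$ otherwise. For $i\ge1$ there is a complex $a$ with $Q_0^*(a)=0\ne Q_i^*(a)$, since these two forms are irreducible and non-proportional. Hence for generic $a$ the forms $\Delta_0(a,\cdot)$ and $\Delta_i(a,\cdot)$ are irreducible and non-proportional.

Fix a generic rational $a$. None of the polynomials $\Delta_0(a,\cdot)$, $\Delta_i(a,\cdot)$ and $\Delta_0(a,\cdot)\Delta_i(a,\cdot)$ is a square. By Hilbert's irreducibility theorem, the rational $b$ at which all of them take non-square values are Zariski dense. A generic such $b$ has the required properties.
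\end{proof}

Rescale the coordinates so that $\cR\subset\Z^{n-2}\times\Z^2$. If $R_i$ is irreducible, let $F_i$ be a primitive integral form proportional to it. Otherwise write $R_i=c_iF_i^2$, where $F_i$ is a primitive integral linear form and $c_i\in\Q$.

We use large parameters $M$, $p_0$, $J$ and $\mu\ge2J$. For each $i\ge1$ choose a finite set $\cP_i$ of primes greater than $p_0$ with $\sum_{p\in\cP_i}1/p\ge\mu$. We require these primes to be inert in $K_0$ and, if $R_i$ is irreducible, to split in $K_i$. This is possible because $K_i\ne K_0$. Let $\cP=\bigcup_i\cP_i$ and $D=\prod_{p\in\cP}p$. Implied constants may depend on the forms and on $\cR$, and on $M$ where indicated. They do not depend on $p_0$, $J$, $\mu$ or $\cP$.

Call $x\in\Z^2$ \emph{primitive} if $x\notin p\Z^2$ for every $p\in\cP$. Such an $x$ lies in exactly one sublattice of index $D$, namely $\Lambda_x=\Z x+D\Z^2$. A basis of a lattice, written as the columns of a matrix $H$, is \emph{$M$-short} if both vectors have length at most $M\sqrt D$. For each sublattice $\Lambda$ of index $D$ that has an $M$-short basis, fix one and call it $H(\Lambda)$. We say that $x$ is \emph{good} if
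\begin{itemize}
\item $x$ is primitive and $\Lambda_x$ has an $M$-short basis;
\item for each $i\ge1$, the integer $F_i(x)$ is divisible by at least $J$ primes of $\cP_i$, and by the square of none.
\end{itemize}
Goodness depends only on $x$ modulo $D^2$.

\begin{lemma}\label{good}
The vectors $x\in\Z^2$ that are not good have density $O(M^{-2}+p_0^{-1}+\mu^{-1})$.
\end{lemma}

\begin{proof}
For each $p$, the conditions $x\in p\Z^2$ and $p^2\mid F_i(x)$ have density $O(p^{-2})$. The conditions $p\mid F_i(x)$, $p\in\cP_i$, are independent and have density at least $1/p$. By Chebyshev's inequality, fewer than $J$ of them hold only on a set of density $O(1/\mu)$.

For primitive $x$, the lattice $\Lambda_x$ is uniformly distributed among the $\sigma(D)=\prod_{p\mid D}(p+1)$ sublattices of index $D$. If one of these has no $M$-short basis, then it contains a nonzero vector of length $O(\sqrt D/M)$. A vector whose coordinates have greatest common divisor $g$ with $D$ lies in $\sigma(g)$ of the lattices. So the number of exceptional lattices is
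\[
\ll\sum_{g\mid D}\sigma(g)\frac{D}{M^2g^2}=\frac D{M^2}\prod_{p\mid D}\Big(1+\frac1p+\frac1{p^2}\Big)\ll\frac{\sigma(D)}{M^2}.\qedhere
\]
\end{proof}

For good $x$ we put $H=H(\Lambda_x)$ and $y=H^{-1}x\in\Z^2$. If $|x|\ll N$, then $|y|\ll MN/\sqrt D$. The next lemma is where the isometries of $R_i$ enter.

\begin{lemma}\label{few}
Let $i\ge1$, and let $x$ range over the good vectors with $|x|\ll N$. For large $N$, the pair $(y,R_i\circ H)$ takes $O_M(N^2/J)$ distinct values.
\end{lemma}

\begin{proof}
Suppose first that $R_i=c_iF_i^2$. If $p\in\cP_i$ divides $F_i(x)$, then $F_i$ vanishes modulo $p$ on $\Lambda_x$. So $F_i\circ H$ is a nonzero integer vector of length $O(M\sqrt D)$ that is divisible by some integer $g\ge J$. There are $\ll\sum_{g\ge J}M^2D/g^2\ll M^2D/J$ such vectors, and there are $O(M^2N^2/D)$ possibilities for $y$.

Now let $R_i$ be irreducible. Identify $\Q^2$ with $K_i$ so that $R_i$ is a multiple of the norm form. Then $\Z^2$ becomes a lattice $\fa\subset K_i$. Let $\cO$ be its ring of multipliers, and let $h$ be the order of the Picard group of $\cO$. Since $p_0$ is large, each $p\in\cP_i$ factors as $p\cO=\fp\bar\fp$ with distinct invertible prime ideals. If $p\mid F_i(x)$, we can name them so that $x\in\fp\fa$.

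Among any $h$ of these ideals $\fp$, some nonempty subset has principal product. Thus there are $\lfloor J/h\rfloor$ disjoint nonempty subsets with principal product. Let $\gamma\cO$ be one such product and put $t=\bar\gamma/\gamma$. Multiplication by $t$ preserves $R_i$ and has determinant $1$. It has bounded operator norm on $\R^2$, provided that in the real quadratic case we first multiply $\gamma$ by a suitable unit of $\cO$.

Both $x$ and $D\fa$ lie in $\gamma\fa$. Hence $t\Lambda_x\subset\bar\gamma\fa\subset\fa$ is a sublattice of index $D$ containing $tx$. The vector $tx$ is primitive. At the primes dividing $\Nm\gamma$, this holds because $F_i(tx)=F_i(x)$ is not divisible by $p^2$. At the other primes, $t$ is an automorphism of $\fa\otimes\Z_p$. Therefore $t\Lambda_x=\Lambda_{tx}$.

Let $\mathcal X$ be the set of all pairs $(x',H')$ in which $x'$ is primitive, $|x'|\ll N$, and $H'$ is an $O(M)$-short basis of $\Lambda_{x'}$. We have shown that $(tx,tH)\in\mathcal X$. The map
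\[
(x',H')\mapsto(H'^{-1}x',\,R_i\circ H')
\]
sends this pair to $(y,R_i\circ H)$. Different subsets give different $t$, so every value $(y,R_i\circ H)$ has at least $\lfloor J/h\rfloor$ preimages in $\mathcal X$.

Finally, a lattice of covolume $D$ with an $O(M)$-short basis has no nonzero vector shorter than a constant times $\sqrt D/M$. So it has only $O_M(1)$ such bases, and $|\mathcal X|\ll_MN^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{seq}]
Let $\cB$ be the set of integer $(n-2)\times2$ matrices with entries at most $\sqrt D$ in absolute value. Consider all pairs consisting of a point $(u,x)\in\cR$ with $x$ good and a matrix $B\in\cB$. To such a pair we attach the label $(H,B)$, where $H=H(\Lambda_x)$, and the base point
\[
\xi=(u_0,y),\qquad y=H^{-1}x,\qquad u_0=u-By .
\]
The label and the base point determine the pair, and the base points with a given label form a region. We have $|u_0|\ll MN$ and
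\[
Q_i(u,x)=S_i\big(u_0+(B+C_iH)y\big)+R_i(Hy).
\]
Thus $Q_i(u,x)$ depends only on $\xi$ and on
\[
\kappa_i(H,B)=(B+C_iH,\;R_i\circ H).
\]
We check the three hypotheses of Lemma~\ref{removal}.

(i) Suppose that $\kappa_0(H,B)=\kappa_0(H',B')$. The matrix $t=H'H^{-1}$ preserves $R_0$, and its entries lie in $\Z[1/D]$ and are $O(M^2)$. Every $p\in\cP$ is large and inert in $K_0$, so $F_0$ has no nontrivial zero modulo $p$. Hence
\[
\Z_p^2=\{x\in\Q_p^2:F_0(x)\in\Z_p\},
\]
and $t$ preserves this set. It follows that $t$ is an integer matrix. So there are $O_M(1)$ choices for $H'$, and each determines $B'$. We may take $L=O_M(1)$.

(ii) The matrices $B+C_iH$ have bounded denominators and entries $O(M\sqrt D)$, so there are $O_M(|\cB|)$ of them. There are $O_M(N^{n-2})$ choices for $u_0$. Together with Lemma~\ref{few}, this gives $\cK\ll_M|\cB|N^n/J$.

(iii) For $(A,R)$ in the image of $\kappa_0$, put $G_{A,R}(u_0,y)=f(S_0(u_0+Ay)+R(y))$. The forms $R=R_0\circ H$ are anisotropic over $\Q$, and all have the same discriminant. Two distinct ones differ by a form of rank $2$. Indeed, adding $cy_1^2$ to $R$, in any rational coordinates, changes the discriminant by $-4cR(0,1)$, which is nonzero for $c\ne0$. Since $\dim U=n-2\ge5$, Proposition~\ref{p2} shows that the functions $G_{A,R}$ are uncorrelated.

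We have $|\cE|\ll|\cB|N^n$, and each point of $\cR$ with $x$ good is counted exactly $|\cB|$ times. Lemmas~\ref{removal} and~\ref{good} now give
\[
\limsup_{N\to\infty}N^{-n}\Big|\sum_{v\in\cR}f(Q_0(v))\prod_{i=1}^rf_i(Q_i(v))\Big|\ll M^{-2}+p_0^{-1}+\mu^{-1}+O_M(J^{-1/2}).
\]
Choose $M$ and $p_0$ large, then $J$, and then $\mu$. This proves Theorem~\ref{seq}, and with it Theorem~\ref{main}.
\end{proof}

\section{Proof of Theorem~\ref{thm-indep} and Corollary~\ref{cor-dickman}}\label{s6}

To deduce Theorem~\ref{thm-indep} from Theorem~\ref{main}, we need Gowers uniformity for arbitrary functions of $\Omega$. In this section $s\ge2$ is fixed and $X\in\N$. We write $\|F\|$ for $\|F1_{[X]}\|_{U^s(X)}$.

\begin{proposition}\label{unif}
Uniformly over all real sequences $a$ with $|a|\le1$,
\[
\big\|a\circ\Omega-\E_{m\le X}a(\Omega(m))\big\|=o_{X\to\infty}(1).
\]
\end{proposition}

We first prove invariance under the shift. The argument compares primes with products of two primes, as in \cite{TT,BR}. It uses the Gowers uniformity of the primes. Let $\Lambda'(b)=\log b$ for $b$ prime and $\Lambda'(b)=0$ otherwise. Let $W=\prod_{p\le w}p$ and $\nu_c(t)=\frac{\varphi(W)}W\Lambda'(Wt+c)-1$. By \cite[Theorem 7.2]{GT10} together with \cite{GT12,GTZ} (see \cite[Lemma 5.3]{TT}),
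\begin{equation}\label{primes}
\varepsilon(w):=\frac1w+\limsup_{T\to\infty}\ \max_{c\in[W],\ (c,W)=1}\|\nu_c1_{[T]}\|_{U^s(T)}\longrightarrow0\qquad(w\to\infty).
\end{equation}

\begin{lemma}\label{shift}
Uniformly over real $a$ with $|a|\le1$, we have $\|a(\Omega+1)-a(\Omega)\|=o_{X\to\infty}(1)$.
\end{lemma}

\begin{proof}
Let $F=(a(\Omega+1)-a(\Omega))1_{[X]}$, and let
\[
F^*(m)=X^{-s}\sum_{h\in\Z^s}\ \prod_{\omega\in\{0,1\}^s\setminus\{0\}}F(m+\omega\cdot h).
\]
Then $F^*=O(1)$ and $\|F\|^{2^s}=\Sigma_1-\Sigma_0$, where $\Sigma_j=\E_{m\le X}a(\Omega(m)+j)F^*(m)$. Define the bounded function
\[
\Psi(b)=\frac bX\sum_{k\le X/b}a(\Omega(k)+2)F^*(bk).
\]

Let $w$ be large. Choose a finite set $\cP'$ of primes greater than $w$ with $\mu'=\sum_{q\in\cP'}1/q\ge w$. Let $j_0$ be large in terms of $w$ and $\cP'$, and put
\[
I=\big(2^{j_0},\,2^{\lceil e^w\rceil j_0}\big],\qquad\mu=\sum_{p\in I}\frac1p\asymp w .
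\]
Finally let $X$ be large. We apply the Tur\'an--Kubilius inequality once to $\Sigma_1$ and twice to $\Sigma_0$. This gives
\begin{equation}\label{tk}
\Sigma_1=\frac1\mu\sum_{p\in I}\frac{\Psi(p)}p+O(w^{-1/2}),\qquad
\Sigma_0=\frac1{\mu\mu'}\sum_{q\in\cP'}\sum_{p\in I}\frac{\Psi(qp)}{qp}+O(w^{-1/2}).
\end{equation}

Put $\psi(b)=\frac W{\varphi(W)}\frac{1_{(b,W)=1}}{b\log b}$. We claim that, for $d\in\{1\}\cup\cP'$,
\begin{equation}\label{model}
\sum_{p\in I}\frac{\Psi(dp)}p=\sum_{b\in I}\psi(b)\Psi(db)+O(\varepsilon(w)\mu).
\end{equation}
Let $g$ and $T$ be positive integers with $gT\ll X$, and let $c'\in\Z$. Split each $h_i$ in the definition of $F^*$ into residue classes modulo $g$. The Gowers--Cauchy--Schwarz inequality on $\Z$ then gives
\begin{equation}\label{gcs}
\Big|\sum_{t\le T}\nu_c(t)F^*(gt+c')\Big|\ll T\,\|\nu_c1_{[T]}\|_{U^s(T)}\Big(\frac X{gT}\Big)^\theta,\qquad\theta=1-\frac{s+1}{2^s}<1 .
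\end{equation}
A dyadic block $(P,2P]\subset I$ contributes to the difference of the two sums in \eqref{model} the amount
\[
\frac dX\sum_{k\le X/(dP)}a(\Omega(k)+2)\sum_{P<b\le\min(2P,\,X/(dk))}\Big(\Lambda'(b)-\frac W{\varphi(W)}1_{(b,W)=1}\Big)\frac{F^*(dkb)}{\log b}.
\]
Write $b=Wt+c$, sum by parts, and use \eqref{primes} and \eqref{gcs} with $g=dkW$. The inner sum is
\[
\ll\varepsilon(w)\frac P{\log P}\Big(\frac X{dkP}\Big)^\theta .
\]
Since $\theta<1$, the block contributes $O(\varepsilon(w)/\log P)$. Summing over the blocks proves \eqref{model}.

For large $j_0$ we have $\psi(b)/q=(1+o(1))\psi(qb)$ uniformly for $b\in I$ and $q\in\cP'$. Replacing $I$ by $qI$ changes a set of $\psi$-mass $o(1)$. So \eqref{tk} and \eqref{model} yield
\[
\Sigma_1-\Sigma_0=\frac1\mu\sum_{b\in I}\psi(b)\Psi(b)\Big(1-\frac1{\mu'}\sum_{q\in\cP'}1_{q\mid b}\Big)+O\big(\varepsilon(w)+w^{-1/2}\big).
\]
As $j_0\to\infty$, the measure $\psi/\mu$ on $I$ has mass tending to $1$ and becomes equidistributed modulo $\prod_{q\in\cP'}q$. The bracket therefore has mean square $O(1/\mu')$. Hence $\Sigma_1-\Sigma_0\ll\varepsilon(w)+w^{-1/2}$, and we let $w\to\infty$.
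\end{proof}

\begin{proof}[Proof of Proposition~\ref{unif}]
Let $w$, $u$ and $J$ be large, and put $\tilde a(k)=\E_{j\le J}a(k+j)$. By Lemma~\ref{shift}, $\|a\circ\Omega-\tilde a\circ\Omega\|\to0$.

Let $\Omega^*(m)$ count the primes $p\in(w,X^{1/u}]$ that divide $m$. The nonnegative function $\Omega-\Omega^*$ has mean $O(w+u)$ on $[X]$, and $|\tilde a(k+1)-\tilde a(k)|\le2/J$. Consequently
\[
\|\tilde a\circ\Omega-\tilde a\circ\Omega^*\|^{2^s}\ll(w+u)/J .
\]

Choose $(m,h)\in\Z^{s+1}$ uniformly, subject to $m+\omega\cdot h\in[X]$ for all $\omega\in\{0,1\}^s$. For $p\in(w,X^{1/u}]$ let $T_p=\{\omega:p\mid m+\omega\cdot h\}$. Compare the family $(T_p)$ with the model in which $(m,h)$ is uniform modulo each $p$, independently. The two laws have total variation distance $O(u^{-1/2})+o(1)$.

This is Kubilius's lemma, and we recall the reason. By Markov's inequality, the configurations in which the primes with $T_p\ne\emptyset$ have product greater than $X^{1/\sqrt u}$ have model probability $O(u^{-1/2})$. For every other configuration we use the fundamental lemma of the sieve \cite[Lemma 6.8]{FI}, in dimension $2^s$ and with level $X^{1/\sqrt u}$. It bounds the true probability below by $1-O(e^{-\sqrt u})$ times the model probability, up to a remainder. The remainders add up to $X^{-1+O(u^{-1/2})}$.

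In the model, $T_p$ equals a given singleton with probability $1/p+O(p^{-2})$, and it has two or more elements with probability $O(p^{-2})$. So, up to a further error $O(1/w)$, the $2^s$ variables $\Omega^*(m+\omega\cdot h)$ are independent and identically distributed. If $c$ is the mean of $\tilde a$ under their common law, then
\[
\|\tilde a\circ\Omega^*-c\|^{2^s}\ll w^{-1}+u^{-1/2}+o(1).
\]
Choosing first $w$ and $u$, and then $J$, we make $\|a\circ\Omega-c\|$ as small as we please for large $X$. Since $|\E_{m\le X}F(m)|\ll\|F\|$ for every $F$, we may replace $c$ by the mean of $a\circ\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-indep}]
We may assume that the $a_i$ are real. Let $X=CN^2$, where $C$ is an integer bounding all $|Q_i|$ on $[0,1]^n$. Put $c_i=\E_{m\le X}a_i(\Omega(m))$. Apply Proposition~\ref{unif} separately to positive and to negative arguments. It gives $\|a_i\circ\Omega-c_i\|_{U^s(X)}\to0$ for every $s$, uniformly in $a_i$. By Theorem~\ref{main}, with each $Q_i$ in turn playing the role of $Q_0$, we can replace the factors $a_i(\Omega(Q_i(v)))$ by $c_i$ one at a time, with total error $o(1)$.

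For large $N$, the integers $\lfloor\log\log X\rfloor$ and $\lfloor\log\log N\rfloor$ differ by at most $1$. The weights of $\E^{2\mathrm{bin}}_{k\le L}$ and $\E^{2\mathrm{bin}}_{k\le L+1}$ differ by $o(1)$ in $\ell^1$. So both formulas follow from \eqref{brr}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-dickman}]
Lachand \cite[Theorem 1.1]{Lachand} proved the following. Take finitely many pairwise affinely independent linear forms, and a convex body in $[-X,X]^d$ on which they take values in $[0,X]$. Then the number of lattice points of the body at which the $j$-th form is $X^{1/u_j}$-friable for every $j$ equals the volume times $\prod_j\rho(u_j)$, up to $o(X^d)$. The error is uniform for bounded $u_j$.

Take $X=CN^2$ as above, apply this to subfamilies of the forms $m+\omega\cdot h$, and expand the Gowers norm. Since $\rho$ is continuous, we find that all $U^s(X)$ norms of $1_{P^+(m)\le N^{2/u_i}}-\rho(u_i)$ tend to zero. Theorem~\ref{main} now lets us replace each indicator function by $\rho(u_i)$.
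\end{proof}

\end{document}
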